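\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\inv}{\mathrm{inv}}

\title{Irreducible families of Galois covers of the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $G$ be any finite quasi-$p$ group. We classify up to deformation the $G$-Galois covers of the affine $k$-line whose inertia group contains a Sylow $p$-subgroup $S$. Finitely many such covers lie in one irreducible family with constant inertia if and only if they have the same lifting invariant. This invariant ranges over the conjugacy classes of $N_{\tilde G}(S)/S$, where $\tilde G$ is the universal prime-to-$p$ central extension of $G$. The result is an analogue of the Conway--Parker theorem for covers with a single wild branch point. When $p$ strictly divides $|G|$, it applies to every $G$-Galois cover of the affine line.\\
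2020 MSC: 14H30, 14H10, 12F12 and 14G22.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $G$ be a nontrivial finite group. By a {\it cover of the affine line} we mean a connected $G$-Galois cover $\phi:Y\to\PP_k$ that is \'etale away from $\infty$. Abhyankar \cite{Ab57} predicted that one exists exactly when $G$ is {\it quasi-$p$}, that is, generated by its $p$-elements. Raynaud proved this \cite{Ra}, and Harbater settled the case of a general affine curve \cite{Ha94}. Later work has concentrated on Abhyankar's Inertia Conjecture \cite{Ab01}, which predicts the possible inertia groups. For instance, it was verified for $A_p$ and ${\rm PSL}_2(\mathbb F_p)$ in \cite{BP}, for $A_{p+2}$ with $p\equiv 2 \bmod 3$ in \cite{MP}, and for more alternating groups in \cite{Das}.

These are all existence statements. In characteristic $0$, Riemann's Existence Theorem also tells us how covers fit into families. Clebsch proved that the simply branched covers of given degree and genus form one irreducible family. For an arbitrary group, the Conway--Parker theorem \cite{FV,Wo} shows that the families with many branch points are classified by an invariant derived from the Schur multiplier. A wildly ramified cover deforms without moving its branch point, so the same question arises for the affine line: which covers lie in a common irreducible family?

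Harbater showed that the moduli space is a union of affine spaces when $G$ is a $p$-group \cite{Ha80}. Zhang constructed moduli spaces for cyclic-by-$p$ and $p'$-by-$p$ groups \cite{Zh}. Parameter spaces for the local cover at $\infty$, and the global deformations they induce, are studied in \cite{BM,FM,Pr,TY}. These local results do not decide whether two global covers with the same behavior at $\infty$ deform into one another. We answer that question for every $G$, provided that the inertia group contains a Sylow $p$-subgroup.

Call such a cover a {\it Sylow cover}. Fix a Sylow $p$-subgroup $S\subset G$ and a compatible system of prime-to-$p$ roots of unity. A Sylow cover has a point with inertia group $I=S\rtimes\mu$, where $\mu$ is cyclic. The canonical generator of $I/S$ determines a conjugacy class in $N_G(S)/S$, the {\it tame monodromy}. Let $C$ be the prime-to-$p$ part of $H_2(G,\ZZ)$. Since $G^{\rm ab}$ is a $p$-group, there is a universal central extension
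$$1\to C\to\tilde G\to G\to 1$$
with prime-to-$p$ kernel. The group $\tilde G$ is quasi-$p$ and its Schur multiplier is a $p$-group. We identify $S$ with its unique lift to $\tilde G$. As $H^1(\Aff^1_k,C)=H^2(\Aff^1_k,C)=0$, a Sylow cover $\phi$ lifts uniquely to a Sylow cover with group $\tilde G$. Define the {\it lifting invariant} $\inv(\phi)$ to be the tame monodromy of this lift.

An {\it irreducible family with constant inertia} is a $G$-torsor on $\Aff^1\times T$, where $T$ is a smooth irreducible $k$-variety, whose fibres are connected and have the same inertia groups at $\infty$ as the total space. The higher ramification groups may vary. In Section \ref{Sproof}, we prove:

\begin{theorem}\label{Tmain}
Let $G$ be a finite quasi-$p$ group.
\begin{enumerate}
\item Finitely many Sylow covers with group $G$ are fibres of one irreducible family with constant inertia if and only if their lifting invariants are equal.
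\item Every conjugacy class of $N_{\tilde G}(S)/S$ is a lifting invariant.
\end{enumerate}
\end{theorem}

The substance of the theorem is part (1). Part (2), which contains the Inertia Conjecture for subgroups containing $S$, is a by-product of the proof. For covers with inertia group exactly $S$, the theorem is a uniqueness statement to accompany Abhyankar's conjecture.

\begin{corollary}\label{Cwild}
The deformation classes of $G$-Galois covers of the affine line with inertia group $S$ are in bijection with the prime-to-$p$ part of $H_2(G,\ZZ)$. If $H_2(G,\ZZ)$ is a $p$-group, then any finite set of such covers lies in one irreducible family.
\end{corollary}

When $p$ strictly divides $|G|$, every cover is a Sylow cover. For example, if $p\geq 11$, the $A_p$-Galois covers of the affine line fall into exactly $p-1$ classes, and the $A_{p+2}$-Galois covers into exactly $2(p-1)$; see Corollary \ref{Calt}.

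The main step is to merge several wild branch points into one, in a way that is canonical up to deformation. This is easy if the wild inertia is a Sylow subgroup all along the tree joining the branch points in the Berkovich line. In Section \ref{Sconn}, we use Keel's semiampleness theorem to show that, in a large family, the locus where the inertia is nontrivial along this tree is nonempty and connected. In Section \ref{Smerge}, we apply this to the groups $N_G(Q)/Q$, for $p$-subgroups $Q$ of increasing order, until the inertia is Sylow. This induction follows the pattern of Alperin's fusion theorem. Merging then allows us, in Section \ref{Szero}, to transfer the Conway--Parker theorem from characteristic $0$ through bad reduction. The use of Runge approximation and of semi-stable reduction goes back to Raynaud \cite{Ra}.

\section{Background}

\subsection{Families of covers}

Let $K$ be the completed algebraic closure of $k((t))$; it contains its residue field $k$. Analytic spaces are those of \cite{Be}. A {\it base} is a connected $K$-affinoid space $T$, smooth in the rigid sense. A statement holds {\it locally on $T$} if it holds on an affinoid \'etale neighborhood of every Berkovich point. A function on $T(K)$ that is locally constant in this sense is constant.

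A {\it coordinate} is a function of degree one on $\PP$. A {\it domain} is the complement of a nonempty finite union of open discs $|z_i|<r_i$, where the closed discs $|z_i|\leq r_i$ are disjoint. Its {\it circles} are the affinoids $|z_i|=r_i$. We also use domains relative to a base.

A {\it family of covers} with group $H$ consists of a finite set $\Sigma$ of disjoint sections of $\PP_T$ and an $H$-torsor on the complement, meromorphic along $\Sigma$. From now on, covers may be disconnected unless stated otherwise, and they need not ramify at every point of $\Sigma$. Torsors on domains can be patched along circles, and the result is algebraic over $\CO(T)$ by rigid GAGA.

Reductions of a torsor to a subgroup, and isomorphisms of torsors, correspond to open and closed subsets of finite covers. So if they are given over a compact subset of a geometric fibre, they extend to a neighborhood, locally on $T$. For the same reason, near a section of $\Sigma$ they may be given equally well on an analytic, formal or henselian neighborhood.

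The notation $P\rtimes\mu$ always means that $P$ is a $p$-group and $\mu$ is cyclic of order $m$ prime to $p$. A $P\rtimes\mu$-torsor on a circle, an annulus or a punctured disc is {\it Kummer} if its quotient by $P$ is the torsor $u^m=z$, for some identification of $\mu$ with the $m$-th roots of unity. A family is {\it regular} if along each section, locally on $T$, it is induced from a Kummer torsor whose geometric fibres are connected over the punctured formal disc. In other words, its inertia groups are constant.

These definitions also make sense over smooth varieties. By Popescu's theorem, $\CO(T)$ is a filtered colimit of smooth $k$-algebras, and also of smooth $K$-algebras. Hence a family over a base, with finitely many henselian reductions or isomorphisms, is pulled back from a smooth connected variety over $k$ (or $K$).

\subsection{Wild inertia}

Let $\Lambda(\Sigma)$ be the union of the paths joining the points of $\Sigma$. In a family we form it fibrewise; it is closed in $\PP_T$. For a point $y$ of a torsor, let $W(y)$ be its wild inertia group in the geometric fibre. At a point of type 2, this is the subgroup acting trivially on the residue curve. A point of $\PP$ is {\it wild} if the wild inertia groups above it are nontrivial. We use two standard facts about a single cover.

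\begin{enumerate}
\item[(W1)] In each direction from a point $\xi$ of type 2, there is an open annulus adjacent to $\xi$ on which the cover is induced from a Kummer $P\rtimes\mu$-torsor with $W=P$ along the skeleton. A point of type 3 lies on the skeleton of such an annulus.
\item[(W2)] If $\xi\in\PP_K$ is of type 2 and is not wild, then near $\xi$ the cover is isomorphic to the base change to $K$ of its reduction.
\end{enumerate}

The first follows from semi-stable reduction. The second holds because the local ring at $\xi$ is henselian.

Consider a torsor $w^p-w=h(u)$ on a disc or annulus. After discarding terms of norm less than $1$, $h$ is a Laurent polynomial. Replacing $cu^{pj}$ by $c^{1/p}u^j$ repeatedly gives {\it reduced coefficients} $c_j$ for $p\nmid j$. In a family, the $|c_j|$ are continuous on the base. The point of radius $r$ is wild if and only if some $|c_j|r^j>1$. The torsor is geometrically connected over the disc of radius $r$ if and only if some $|c_j|r^j\geq1$. Recall also that a subgroup of $P$ equals $P$ if no nonzero character $P\to\mathbb F_p$ vanishes on it.

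\begin{lemma}\label{Lsemi}
Let $y$ be a point of a torsor lying over $\Lambda(\Sigma)-\Sigma$. Then $W(y')\supset W(y)$ for all $y'$ over $\Lambda(\Sigma)$ near $y$. In a regular family with group $P\rtimes\mu$ along a section, $W=P$ on $\Lambda(\Sigma)$ near that section.
\end{lemma}

\begin{proof}
Assume $\infty\in\Sigma$. View $y$ as a geometric point, with image $x$, and let $d(x)$ be the distance from $x$ to $\Sigma-\{\infty\}$. For $\theta<1$, let $W_\theta(y)$ be the stabilizer of the component through $y$ above the closed disc with center $x$ and radius $\theta d(x)$. It increases with $\theta$. Over $\Lambda(\Sigma)$ it equals $W(y)$ for $\theta$ near $1$, since these discs exhaust a generic residue disc.

Choose $\theta<\theta'<1$ with $W_\theta(y)=W(y)$. The discs of radius $\theta'd(x)$ form a family parametrized by the torsor, and the reduction to $W(y)$ extends to a neighborhood of $y$. For each nonzero character of $W(y)$, some reduced coefficient satisfies $|c_j|\theta^j\geq1$ at $y$, in a coordinate with $d(x)=1$. So $|c_j|\theta'^j>1$ near $y$, and $W_{\theta'}(y')=W(y)$ there.

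For the second claim, each nonzero character of $P$ has, at any given point of the base, a reduced coefficient $c_j\neq0$ with $j<0$. Then $|c_j|r^j>1$ nearby for all small $r$.
\end{proof}

\subsection{Lifting through a $p$-group}

The next lemma is a version of Raynaud's approximation argument.

\begin{lemma}\label{Llift}
Let $Q$ be a normal $p$-subgroup of $H$. Let $V$ be a domain over $T$, and let $\Sigma$ be a nonempty set of sections of $V$ avoiding the circles. Suppose given an $H/Q$-torsor on $V-\Sigma$ and lifts of it to $H$ on the circles.
\begin{enumerate}
\item Locally on $T$, these lifts extend to a lift on $V-\Sigma$.
\item If $T$ is a point, any two extensions are joined by a chain of families of extensions over the unit disc.
\end{enumerate}
If nothing is prescribed on the circles, the same holds with $\Sigma$ empty.
\end{lemma}

\begin{proof}
Let $A$ be the ring of functions on $V$ meromorphic along $\Sigma$, and let $A'$ be the affinoid algebra of the circles. By Runge's theorem, $A$ is dense in $A'$, locally on $T$, and globally if $V$ and $\Sigma$ are constant. (It suffices to approximate the idempotents of $A'$ on one fibre with error less than $1$, and then take $p$-power powers.)

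By induction we may assume that $Q$ is elementary abelian. For (2), the induction lifts a chain from a quotient using (1), and then joins consecutive lifts. The $H/Q$-torsor twists $Q$ into a local system $\mathcal Q$ on ${\rm Spec}\,A$. It is the kernel of $F-1$ on a finite projective module $M$ with Frobenius $F$. Thus $H^2(A,\mathcal Q)=0$ and $H^1(A,\mathcal Q)=M/(F-1)M$, and likewise for $M'=M\otimes_A A'$. So a lift exists, and all others are twists of it. On small elements of $M'$, the map $F-1$ has the inverse $-\sum_{i\geq0}F^i$. Since $M$ is dense in $M'$, this proves (1).

Two extensions differ by a pair $(f,w)\in M\times M'$ with $(F-1)w=f$, taken modulo the pairs with $w\in M$. We may therefore assume that $w$ is small. Then $(sf,-\sum F^i(sf))$, for $|s|\leq1$, joins them.
\end{proof}

Let $\bar P$ be the Frattini quotient of $P$. Choose a basis $e_i$ of $\bar P\otimes k$ consisting of eigenvectors for $\mu$. Choose distinct positive integers $n_i$, prime to $p$, such that
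\begin{equation}\label{Ev}
v=\sum e_iu^{-n_i}
\end{equation}
is $\mu$-invariant. Then $d\chi(v)\neq0$ for every nonzero character $\chi$ of $\bar P$. Lifting the torsor $w^p-w=v$ shows that connected Kummer $P\rtimes\mu$-torsors exist over $k((z))$, with any prescribed Kummer quotient.

\begin{lemma}\label{Lbridge}
On the two circles of a closed annulus over $T$, suppose given Kummer $P\rtimes\mu$-torsors with $W=P$ and with the same Kummer quotient. Locally on $T$, they extend to a Kummer torsor on the annulus with one branch point $b$, such that $W=P$ on the skeleton and on the path from the skeleton to $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{Llift}, we may assume $P=\bar P$. Write the annulus as $r\leq|z|\leq r^{-1}$ and take $b=1$. Lemma \ref{Llift} gives an extension $w^p-w=h_0$. Locally on $T$, it has $W=P$ on two end segments $[r,r_1]$ and $[r_1^{-1},r^{-1}]$ of the skeleton, and finitely many reduced coefficients witness this. Choose $\lambda$ with $r<|\lambda|^{-1}<r_1$. For a large power $q$ of $p$, put
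$$g=\lambda z/(z-1)^2,\qquad h=h_0+g^qv.$$
The new term is small on the circles. On the end segments, its exponents are prime to $p$ and of large absolute value, so the witnesses are unchanged. On the rest of the skeleton and on the path to $b$, $|g|$ is bounded below by a constant greater than $1$, and $g$ has a pole at $b$. So for large $q$ and every nonzero $\chi$,
$$\|d\chi(h)\|=|g|^q\,\|d\chi(v)\|>\max(1,|\chi(h)|^{1/p})$$
at all these points, where $\|du\|$ is the radius of the point. At a point that is not wild for $\chi$, we could write $\chi(h)=f^p-f+f_1$ with $|f_1|\leq1$, contradicting this inequality.
\end{proof}

\subsection{Deformations}

We need an algebraic form of the local-global principle for deformations of covers; compare \cite{BM}.

\begin{lemma}\label{Ldef}
Let $T$ be a smooth variety and let $\Sigma\neq\emptyset$ be a finite set of disjoint sections of $\PP_T$. Let $E$ be an $H$-torsor on the punctured henselization along $\Sigma$. Then $H$-torsors on the complement of $\Sigma$, equipped with an isomorphism to $E$ along $\Sigma$, are parametrized by a scheme \'etale over $T$. Its formation commutes with base change.
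\end{lemma}

\begin{proof}
These objects form a stack on the \'etale site of $\PP_T$. Its stalks are $BH$ off $\Sigma$ and a point on $\Sigma$, so it commutes with base change on $T$. By proper base change for ind-finite stacks \cite[VII.2.2]{Gi}, so does its direct image on $T$. The objects have no automorphisms, so this direct image is a sheaf of sets, and is represented by an \'etale algebraic space. Over a normal base, an isomorphism of covers at the generic point extends. Hence the space is separated, and so it is a scheme.
\end{proof}

\section{Connectedness of the wild locus}\label{Sconn}

\subsection{Fixed branch points}

In this subsection, $L$ is a complete algebraically closed extension of $K$. Vectors have the maximum norm.

\begin{lemma}\label{Lbertini}
Let $B$ be an irreducible $L$-variety. Let $g_1,\dots,g_l$ be morphisms from $B$ to affine spaces, each with image of dimension at least $2l$. Then the set $\Omega\subset B^\an$ where $\|g_e\|>1$ for all $e$ is nonempty and connected.
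\end{lemma}

\begin{proof}
Choose successively two $k$-linear combinations of the coordinates of each $g_e$ so that the resulting map $\pi:B\to(\Aff^2)^l$ is dominant. Each choice has to avoid a proper subspace. This shows that $\Omega\neq\emptyset$. Given $b,b'\in\Omega(L)$, we can also arrange, by avoiding two more subspaces, that all $\pi_e(b)$ and $\pi_e(b')$ have norm greater than $1$.

The line in $\Aff^2$ through $z$ with direction $w$ misses the closed unit bidisc if $|\det(z,w)|>\|w\|$. Choose $z''\in(\Aff^2)^l(L)$ so that the lines joining it to $\pi(b)$ and to $\pi(b')$ satisfy this inequality in every factor. This is an open condition. After moving $b,b',z''$ slightly, both lines are general. By Bertini's theorem \cite[I.6]{Jo}, the inverse image of a general line under a dominant morphism from an irreducible variety is irreducible. The two inverse images thus have connected analytifications. They lie in $\Omega$ and meet above $z''$. Since $\Omega$ is open and $L$-points are dense, $\Omega$ is connected.
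\end{proof}

\begin{proposition}\label{Pkeel}
Consider a regular family of covers over a smooth irreducible $L$-variety $B$, with $\Sigma\subset\PP(L)$ constant. Suppose that each point of $B$ lies on a $d$-dimensional subvariety along which every isomorphism class of covers occurs finitely often. Let $J\subset\Sigma$ consist of wildly ramified points. If $d$ is large in terms of $\#\Sigma$, then
$$\Omega_J=\{b\in B^\an:\text{ every point of }\Lambda(J)\text{ is wild for the cover } b\}$$
is nonempty and connected.
\end{proposition}

\begin{proof}
We may assume $\#J\geq2$, $\infty\in J$ and $\#\Sigma\geq3$. The set $\Omega_J$ is open by Lemma \ref{Lsemi}. So we may replace $B$ by any irreducible affine variety that is dominant and generically finite over it. Passing to one component of the cover, we get a smooth family of connected curves $f:Y\to\PP\times B$, such that $f^{-1}(\Sigma)$ is supported on a union $E$ of disjoint sections.

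Keel's theorem \cite[Thm.\ 0.4]{Ke} states that, in characteristic $p$, the log dualizing sheaf of the universal stable pointed curve is semiample, with exceptional locus contained in the boundary. So there are sections $s_j$ of some power $\omega_{Y/B}(E)^{N}$ with two properties. They generate this sheaf on the stable model of every fibre over a valued field. Also, for $y\in Y_b-E$, the projective point $(s_j(y))$ determines $(Y_b,E,y)$ up to finitely many possibilities. Put
$$u_j=s_j/(dx)^N,\qquad F={\rm Norm}_f\Big(\sum\tau_ju_j\Big).$$
This is a polynomial in the variables $\tau_j$ and a rational function of $x$ with poles in $\Sigma$. It determines the marked curve, and hence the cover, up to finitely many possibilities. So the coefficients of its numerator generate a field of transcendence degree at least $d$.

Let $\xi\in\Lambda(J)$ be the point with center $a$ and radius $r$, and let $y$ lie above it. An open disc in $Y_b-E$ maps to a disc avoiding $\Sigma$, so $y$ lies on the skeleton of the stable marked model. After extending scalars and subdividing the skeleton, which preserves the log dualizing sheaf, $y$ is the generic point of a component. There the $s_j$ generate. If $|\lambda|=r$, then $dx/\lambda$ is integral there, and it generates exactly when the residue extension is separable. Thus $r^N\max|u_j(y)|\geq1$, with equality if and only if $W(y)=1$. By Gauss's lemma,
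\begin{equation}\label{Ewild}
\xi\text{ is wild}\iff r^{N\deg f}\,\|F\|_\xi>1.
\end{equation}

Divide $\Lambda(J)$ into at most $2\#\Sigma$ edges $r_1\leq r\leq r_2$, on each of which every $|x-a'|$ with $a'\in\Sigma-\{\infty\}$ is a monomial in $r$. On an edge $e$, condition (\ref{Ewild}) reads
$$\max_i|\varphi_i(b)|\,r^{n_i}>1,$$
where the $\varphi_i\in\CO(B)$ are constant multiples of the nonzero Taylor coefficients of the numerator of $F$. If $r_1>0$, add the term $r_1/r$ to the maximum; if $r_2<\infty$, add $r/r_2$. Then $e$ is entirely wild exactly when the inequality holds for all $r>0$. Exponents $n_i$ of both signs occur. Indeed, at an end in $J$ the left side of the inequality in (\ref{Ewild}) tends to infinity, because $p$ divides the ramification index.

A finite set of closed intervals has empty intersection only if two of them do. Hence $e$ is entirely wild if and only if $\|g_e(b)\|>1$, where $g_e$ has the coordinates
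$$\varphi_i\quad(n_i=0),\qquad \varphi_i^{-n_j}\varphi_j^{\,n_i}\quad(n_i>0>n_j).$$
(This step is an elementary form of Kiselman's minimum principle.) All the $\varphi_i$ are algebraic over the field generated by these coordinates and a single $\varphi_j$ with $n_j<0$. So the image of $g_e$ has dimension at least $d-1$, and Lemma \ref{Lbertini} applies.
\end{proof}

\subsection{Fixed boundary}

Let $D$ be any finite group. A $D$-torsor over $k((z))$ defines a torsor on the punctured disc $0<|z|<1$ over $K$. We call it, and its restrictions to circles, {\it standard}. Its wild inertia is constant along the whole radius.

\begin{definition}
A {\it boundary datum} is a nonempty finite list of standard torsors $E_i$ and radii $r_i<1$ in $|K^*|$. A {\it filling} is a $D$-cover of $\PP$, together with coordinates $z_i$ such that the discs $|z_i|\leq r_i$ are disjoint, and isomorphisms with $E_i$ over these discs. The {\it branch points} of the filling are those outside the discs, and their inertia groups must be $p$-groups. Write $\beta\sim\beta'$ if two fillings are joined by a chain of regular families of fillings.

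Let $J$ be a set of indices for which $E_i$ is wild. A filling is {\it $J$-good} if the tree spanned by its branch points and the points $z_i=0$, for $i\in J$, is entirely wild. It is {\it very good} if this holds for the set of all wild indices.
\end{definition}

\begin{proposition}\label{Pfill}
Let $\beta$ be a filling with at least one branch point. Then $\beta\sim\beta'$ for some $J$-good filling $\beta'$. Any two such $\beta'$ are joined by a chain of regular families of $J$-good fillings.
\end{proposition}

\begin{proof}
Take a regular family of fillings with a branch point $b$. Descend it to a smooth connected $k$-variety $T$, keeping the coordinates $z_i$ and the isomorphisms with $E_i$ along $z_i=0$. Choose a central subgroup of order $p$ in the inertia group at $b$. Over the vector bundle $\CO(Nb)/\CO(-b)$ on $T$, twist the local torsor at $b$ by the tautological Artin--Schreier torsor, and keep the other local torsors. Lemma \ref{Ldef} gives an \'etale scheme over this bundle, with a section over $T$. Discard the locus where the inertia at $b$ drops, and keep in each fibre over $T$ the component meeting the section. This gives a regular family over a smooth $T$-scheme $T^+$ with geometrically irreducible fibres.

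For large $N$, the geometric fibres of $T^+\to T$ satisfy the hypothesis of Proposition \ref{Pkeel}: vary the coefficients whose exponents are prime to $p$. Let $\Omega_J\subset(T^+_K)^\an$ be the open set where the tree in the definition of $J$-good is wild. Its map to $T_K^\an$ is open, with nonempty connected fibres. So $\Omega_J$ is nonempty and connected.

Let $\Omega'$ be the set where the discs $|z_i|\leq r_i$ are disjoint, contain no other branch points, and carry extensions of the isomorphisms with $E_i$. It is open, and it parametrizes fillings. We claim that $\Omega'$ and $\Omega'\cap\Omega_J$ are nonempty and connected.

Give $k$ the trivial absolute value. The projection $(T^+_K)^\an\to(T^+)^\an$ is a proper surjection, and its fibres are connected because $k$ is algebraically closed \cite{Du}. Both $\Omega'$ and $\Omega_J$ are inverse images under it, so we may work in $(T^+)^\an$. This space carries the continuous flow $t\mapsto t^s$, which raises the absolute value to the power $s>0$. The flow preserves $\Omega_J$. Since $E_i$ is defined over $k$, the conditions defining $\Omega'$ hold for $t^s$ exactly when they hold for $t$ with the radii $r_i^{1/s}$. Hence the flow preserves $\Omega'$ for $s\leq1$, and it carries any compact set into $\Omega'$ for small $s$. Applying this to points and to paths proves the claim.

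This proves the first assertion, and the second for fillings in a single family. Suppose that two families, over $T_1$ and $T_2$, share a fibre. Descend that fibre to a variety $T_0$ mapping to both, and use the same branch point, subgroup and $N$ throughout. Then $T_0^+$ maps to $T_1^+$ and to $T_2^+$, and it provides a $J$-good filling common to both. The second assertion follows.
\end{proof}

\subsection{Inserting branch points}

Let $A$ be a closed annulus in a filling $\beta$, avoiding the discs and the branch points. Suppose that over $A$ the cover is induced from a Kummer $P\rtimes\mu$-torsor with $W=P\neq1$ along the skeleton. Replace this torsor, keeping it on the two circles of $A$, by one given by Lemma \ref{Lbridge}. We call the result $\beta^+$ an {\it insertion} on $A$.

\begin{proposition}\label{Pinsert}
Suppose $J\neq\emptyset$. Let $\theta$ be a function on the $J$-good fillings with a branch point, such that:
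\begin{enumerate}
\item[(a)] $\theta$ is constant in regular families of $J$-good fillings;
\item[(b)] $\theta$ is unchanged by an insertion on an annulus whose skeleton is joined to a branch point by a wild path.
\end{enumerate}
Then $\theta$ takes a single value on the $J$-good fillings with a branch point that arise from a given filling by insertions followed by $\sim$. Such fillings exist.
\end{proposition}

\begin{proof}
If $\beta$ has a branch point, put $\theta(\beta)=\theta(\beta')$, where $\beta'\sim\beta$ is $J$-good. This is well defined by (a) and Proposition \ref{Pfill}. We show that $\theta(\beta^+)=\theta(\beta)$.

Choose a chain from $\beta$ to a very good filling. By compactness, the isomorphisms with $E_i$ extend to slightly larger discs along the whole chain. Insertions in these thin collars can be made along the whole chain, so by (b) they do not change $\theta$. Make the same such insertions in $\beta$ and in $\beta^+$. We may now assume that every wild circle is joined to a branch point by a wild path.

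Consider the tree spanned by the branch points of $\beta$, the centers of the wild discs, and the skeleton of $A$. Let $\Lambda_A$ be the component of its wild locus containing that skeleton. Each boundary point $\xi$ of $\Lambda_A$ is of type 2 and is not wild. By (W2), there is a wild standard circle near $\xi$ in the direction of $\Lambda_A$. The side of this circle containing $\xi$ contains a leaf of the tree, and hence a branch point. It is a filling for a new boundary datum. Deform it to a very good filling by Proposition \ref{Pfill}, keeping the cover on the other side. Doing so for each $\xi$ gives a very good $\beta'\sim\beta$ in which $A$ is untouched and is joined to the branch points by wild paths. Thus $\beta'^+\sim\beta^+$, and $\theta(\beta'^+)=\theta(\beta')$ by (b).

Finally, a filling without branch points admits an insertion in a collar of a circle in $J$. The resulting value of $\theta$ is the same for all first insertions. Indeed, any two of the annuli avoid a third in a thin collar, and insertions on disjoint annuli commute.
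\end{proof}

\section{Merging branch points}\label{Smerge}

\begin{notation}\label{Nframed}
Fix $I=S\rtimes\mu\subset G$ and a generator of $I/S$, and write $|S|=p^a$. A {\it framed cover} is a $G$-torsor on $\Aff^1_K$ with a Kummer reduction to $I$ near $\infty$, having the given generator as tame monodromy. Neither the torsor nor the reduction need be connected. Let $\CM$ be the set of framed covers modulo chains of families of framed covers. Affine changes of coordinate are realized by families, so we ignore them.
\end{notation}

\subsection{Marked covers}

\begin{definition}
Consider a family of $G$-covers with $\infty\in\Sigma$. A {\it marking} assigns a $p$-subgroup $R(y)$ to each point $y$ of the torsor over $\Lambda(\Sigma)-\Sigma$, with $R(gy)=gR(y)g^{-1}$, so that:
\begin{enumerate}
\item $R(y')=R(y)W(y')$ for all $y'$ near $y$;
\item near each section other than $\infty$, the torsor reduces to a $p$-group $P$, and $R=P$ on the reduction;
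\item near $\infty$, a reduction as in Notation \ref{Nframed} is given, and $R=S$ on it.
\end{enumerate}
The marking has {\it level $n$} if $|R(y)|\geq p^n$ for all $y$. An {\it invariant of level $n$} is a function on the marked covers of level $n$ over $K$ which is constant in marked families of level $n$, and is unchanged when an unramified point other than $\infty$ is removed from $\Sigma$.
\end{definition}

Suppose that two marked covers agree outside a domain $V$. Suppose that over $V$ they are induced from two lifts to $H$ of one $H/Q$-torsor, and that their markings are the inverse images of the same subgroups of $H/Q$. By Lemma \ref{Llift}(2), they are joined by marked families of the same level. We say that they differ by {\it surgery}.

\begin{theorem}\label{Tmerge}
There is an invariant $\Theta$ of level $0$, with values in $\CM$, which sends every framed cover to its class.
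\end{theorem}

We first construct $\Theta$ in level $a$. Here $R$ is a locally constant Sylow subgroup. The locus $R=S$ extends to a reduction to $N_G(S)$ over a domain $V$ containing $\Lambda(\Sigma)$. Its quotient by $S$ is \'etale away from $\infty$. By Lemma \ref{Llift}(1), this quotient has a lift which is branched only at $\infty$ and is unchanged on the circles of $V$. Patching gives a framed cover, and we let $\Theta$ be its class. By Lemma \ref{Llift}(2), this class does not depend on the lift. A lift for a smaller $V$ or $\Sigma$ is also a lift for a larger one, and the construction works locally in families. So $\Theta$ is an invariant of level $a$. Theorem \ref{Tmerge} now follows from the next proposition.

\subsection{Lowering the level}

\begin{proposition}\label{Plevel}
For $n<a$, every invariant $\Theta$ of level $n+1$ extends to an invariant of level $n$.
\end{proposition}

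\begin{proof}
Let $\psi$ be a marked cover of level $n$, with tree $\Lambda=\Lambda(\Sigma)$. Its {\it critical set} is the closed subset of $\Lambda$ where $|R|=p^n$, including the ends near which this holds. It does not contain $\infty$. By (W1), it has finitely many components.

\medskip
{\it Step 1: pieces.} A {\it piece} is a domain $U$ meeting $\Lambda$, with $\infty\notin U$ and with no point of $\Sigma$ on its circles, together with a reduction to $N_G(Q)$ near $U$, where $|Q|=p^n$. Put $D=N_G(Q)/Q$. We require that:
\begin{enumerate}
\item[(i)] near $U$, the marking is the inverse image of the wild inertia of the $D$-torsor;
\item[(ii)] the $D$-torsor is standard on each circle;
\item[(iii)] each circle met by $\Lambda$ is wild for the $D$-torsor.
\end{enumerate}
A piece determines a boundary datum, a filling $\beta_U$, and the set $J\neq\emptyset$ of circles met by $\Lambda$. A {\it system} is a finite set of disjoint pieces covering the critical set.

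Over a component of the critical set, $R$ is locally constant, so the locus $R=Q$ gives a reduction to $N_G(Q)$ on a neighborhood. The $D$-torsor is not wild on that component. By (W1) and (W2), the component has arbitrarily small neighborhoods which are pieces. We call the resulting systems {\it small}.

Let $\beta$ be a $J$-good filling with a branch point, for the boundary datum of $U$. By Lemma \ref{Llift}, lift it to $N_G(Q)$ outside its open discs, with no new branch points, so that it agrees with $\psi$ on the circles. Patch in the restrictions of $\psi$ to the discs complementary to $U$. Mark the new part by rule (i), which is possible by Lemma \ref{Lsemi}. Call the result $\psi[\beta]$; it is unique up to surgery. Doing this in all the pieces of a system gives a marked cover $\psi[\beta_1,\dots,\beta_l]$ of level $n+1$.

As a function of any one $\beta_j$, the value $\Theta(\psi[\beta_1,\dots,\beta_l])$ satisfies the hypotheses of Proposition \ref{Pinsert}. Condition (a) holds because the lifts exist locally in families. For (b), add the inserted point to $\Sigma$. Extend the marking by rule (i) along the wild path, and by the inverse image of $P$ over the whole annulus. The covers before and after the insertion then differ by surgery on the annulus. The same argument gives:
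\begin{enumerate}
\item[$(*)$] Suppose that $U$ contains no point of $\Sigma$ and that $\beta_U$ is $J$-good. Filling $U$ with an insertion next to a circle of $J$ gives the same value of $\Theta$ as leaving $U$ unchanged.
\end{enumerate}

\medskip
{\it Step 2: definition.} Choose a system. For each piece $U_j$, choose a $J_j$-good filling $\beta_j$ with a branch point, obtained from $\beta_{U_j}$ by insertions followed by $\sim$. Put
$$\Theta'(\psi)=\Theta(\psi[\beta_1,\dots,\beta_l]).$$
By Proposition \ref{Pinsert}, this does not depend on the $\beta_j$.

To see that it does not depend on the system, compare it with a small system inside it. Let $U$ be one of the larger pieces. The fillings chosen for the small pieces in $U$, patched to the rest of $\beta_U$, form a filling obtained from $\beta_U$ by insertions followed by $\sim$. It is $J$-good, since the rest of $\Lambda\cap U$ is not critical. So it is an allowed choice for $U$, unless it has no branch point, and in that case $(*)$ applies. Thus the two systems give the same value. Any two systems contain a common small one, so $\Theta'$ is well defined. The empty system shows that $\Theta'$ extends $\Theta$.

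\medskip
{\it Step 3: removing points.} Let $\Sigma_0\subset\Sigma$ contain $\infty$ and the branch locus, and let $\Lambda_0$ be its tree. Take a small system for $\Sigma$. Its pieces that meet $\Lambda_0$ form a system for $\Sigma_0$. Choose very good fillings for all the pieces, and then remove from the resulting cover the remaining points of $\Sigma-\Sigma_0$. This does not change $\Theta$.

Let $U$ be a filled piece not meeting $\Lambda_0$, with no filled piece beyond it as seen from $\Lambda_0$. The tree now meets only the circle of $U$ facing $\Lambda_0$. Let $J$ consist of this circle. The filling $\beta_U$ has no branch point, so it is $J$-good. By Proposition \ref{Pinsert} for this $J$, and by $(*)$, we can restore $\psi$ on $U$ without changing $\Theta$. Repeating this restores all the pieces that do not meet $\Lambda_0$. So $\Theta'$ has the same value for $\Sigma$ and $\Sigma_0$.

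\medskip
{\it Step 4: families.} Let $\psi_t$ be a marked family of level $n$ over $T$, and let $t_0$ be any point of $T$. In the geometric fibre at $t_0$, choose small neighborhoods of the components of the critical set as in Step 1, omitting condition (ii). Spread them out, using (W1), Lemma \ref{Lsemi} and the compactness of the tree. Locally on $T$, we obtain domains $U_j$ satisfying (i), on which the $D$-torsors are \'etale. Just inside each circle we obtain a closed annulus avoiding $\Sigma$, on which the $D$-torsor is induced from a Kummer $P\rtimes\mu$-torsor with $W=P$ along the skeleton. The trees meet only annuli with $P\neq1$. Every critical set lies in the union of the $U_j$ and avoids the annuli.

If $P=1$, the $D$-torsor on the middle circle of the annulus is standard and independent of $t$. If $P\neq1$, we make it so by applying Lemma \ref{Lbridge} to each half of the annulus, using on the middle circle a standard torsor obtained from (\ref{Ev}). Lift these changes to $N_G(Q)$. This gives a marked family $\psi_t^+$ of level $n$, with two new branch points in each wild annulus.

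We claim that $\Theta'(\psi^+_t)=\Theta'(\psi_t)$ for $t\in T(K)$. Add the new points to $\Sigma$ for $\psi_t$. Extend the marking by rule (i) off the wild annuli, and by the inverse image of $P$ on them. By Step 3, this does not change $\Theta'(\psi_t)$. The two covers now have the same critical set, and it avoids the wild annuli. After filling a common small system, they differ by surgery on these annuli. This proves the claim.

The middle circles bound a system for $\psi_t^+$ whose boundary data do not depend on $t$. The fillings it determines form regular families over $T$. So one choice of $\beta_1,\dots,\beta_l$ serves for all $t$. Locally on $T$, the covers $\psi_t^+[\beta_1,\dots,\beta_l]$ form a marked family of level $n+1$. Hence $\Theta'(\psi_t)$ is locally constant, and so constant.
\end{proof}

\begin{lemma}\label{Ldisc}
Let $\psi$ be a marked cover. Suppose that its reduction to $I$ at $\infty$ extends over a closed disc whose interior contains $\Sigma$, with $R\subset S$ on this reduction. Then $\Theta(\psi)=\Theta(\psi')$ for a marked cover $\psi'$ of level $a$ which has the same properties and agrees with $\psi$ on the complementary disc.
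\end{lemma}

\begin{proof}
Small pieces lie in the disc and reduce to $N_I(Q)$ with $Q\subset S$. Choose the fillings with group $N_I(Q)/Q$ and their lifts with group $N_I(Q)$, and induce. Then the hypotheses are preserved each time the level increases.
\end{proof}

\section{Comparison with characteristic zero}\label{Szero}

\subsection{Nodal curves}

A {\it nodal $G$-curve} is a connected projective nodal curve $Y$ over $K$, with an action of $G$ and a smooth point $y_\infty$, such that:
\begin{enumerate}
\item $Y/G$ has arithmetic genus $0$;
\item the stabilizer of a node preserves both branches and acts on their tangent lines by inverse characters;
\item near $y_\infty$ the action is generically free, with inertia group $I$ and the tame monodromy of Notation \ref{Nframed};
\item smooth points outside $Gy_\infty$ have $p$-groups as stabilizers.
\end{enumerate}

Lift the dual tree of $Y/G$ to $Y$. For a component $Y_v$ in this lift, let $D_v$ be its stabilizer and let $Q_v$ be the $p$-group acting trivially on it. Let $Y_v'$ be the twist of $Y_v$ by the $|Q_v|$-power Frobenius. It is a $D_v/Q_v$-Galois cover of $X_v=Y'_v/D_v\simeq\PP$.

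Choose a finite set of {\it special points} on each $X_v$, including the images of the nodes and the branch points. Each special point $e$ has a group $I_e=P_e\rtimes\mu_e$, the stabilizer of a point above it. A closed disc centered at $e$ is {\it admissible} if $Y_v'$ reduces over it to a Kummer $I_e/Q_v$-torsor with $W=P_e/Q_v$ along the radius. All small discs are admissible. Choose disjoint admissible discs, and let $V_v\subset X_v$ be the complementary domain.

\begin{definition}
A {\it realization} of $Y$ is a marked cover of the following form. The line is the union of the domains $V_v$, embedded by M\"obius maps, of an annulus joining the two circles at each node, and of a disc at each other special point. The disc corresponding to $y_\infty$ contains $\infty$. Over $V_v$ there is no point of $\Sigma$, the cover is induced from a lift of $Y_v'$ to $D_v$, and $R$ is the inverse image of the wild inertia of $Y_v'$. Over the annulus or disc at $e$, the cover is induced from a Kummer $I_e$-torsor extending those on the circles, and $R=P_e$.
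\end{definition}

\begin{lemma}\label{Lreal}
Realizations exist, and $\Theta$ takes the same value $\Theta(Y)$ on all of them. This value is constant in a connected family of nodal $G$-curves in which the dual graph and all the groups are constant and the covers $Y_v'\to X_v$ form regular families.
\end{lemma}

\begin{proof}
Suppose that $\mu_e$ acts on the branches at a node by the characters $\chi^{\pm1}$. Because of the Frobenius twist, it acts on the two local quotients by $P_e$ through $\chi^{\pm|P_e|}$. So the two Kummer quotients extend across the annulus. Now apply Lemma \ref{Llift}, first on the $V_v$ with no boundary conditions, and then on each annulus and disc with a branch point. This gives existence, also locally in families by Lemma \ref{Lsemi}.

Fix the $V_v$. In coordinates that make the two discs at a node unit discs, the gluing has the form $z=\alpha+\lambda^m/(z'-\alpha')$ with $|\alpha|,|\alpha'|<1$ and $0<|\lambda|<1$. Here $\lambda$ also records the identification of the Kummer quotients. These parameters, and the position of $\infty$, range over a connected space. For fixed parameters, we may add points to $\Sigma$ in the annuli and discs, and Lemma \ref{Llift} then joins any two realizations by marked families. So $\Theta$ depends at most on the $V_v$. Finally, a realization remains one when the admissible discs are enlarged, or when a special point is added with a small disc inside $V_v$.
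\end{proof}

\begin{lemma}\label{Lspec}
Suppose that $Y$ has a semi-stable $G$-model whose special fibre $Y_0$ is a nodal $G$-curve. Suppose that the smooth points of $Y$ above special points reduce to distinct smooth points. Then $\Theta(Y)=\Theta(Y_0\otimes_kK)$.
\end{lemma}

\begin{proof}
Take a realization $\psi$ of $Y$ with very small admissible discs. We check that it also realizes $Y_0\otimes K$. A component $w$ of $Y_0$ in the reduction of $Y_v$ gives a point $\xi_w\in V_v$. There $Y_v'$ has decomposition group $D_w/Q_v$ and inertia group $Q_w/Q_v$. The quotient by $Q_w/Q_v$ is purely inseparable of degree $|Q_w/Q_v|$ on residue curves, so its reduction is $Y'_{0,w}$. By (W2), near $\xi_w$ the cover $\psi$ is induced from a lift of $Y'_{0,w}\otimes K$ to $D_w$. Take for $V_w$ a small domain around $\xi_w$.

The remaining regions are annuli and discs lying in the tubes of points of $Y_0/G$, joined to the annuli and discs of $\psi$. On each, $\psi$ reduces to the stabilizer $P_e\rtimes\mu_e$ of a point of $Y_0$, with Kummer quotient. In a tube, the tree follows the skeleton of an annulus, or the radius of a disc whose center is fixed by the stabilizer. The group $P_e$ acts trivially on the residue curves along such a segment. So $R=P_e$ throughout these regions.
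\end{proof}

\subsection{Reduction and lifting}

Let $L$ now be the completed algebraic closure of the fraction field of the Witt vectors of $k$. A {\it pointed cover} is a connected $G$-Galois cover of $\PP_L$ with a point $y$ above $\infty$, whose inertia group is $\mu$ with the given tame monodromy, such that all inertia groups above $\Aff^1$ are $p$-groups.

Mark the ramification points, the orbit of $y$, and two more fibres, and take the stable reduction. All fixed points on the generic fibre are marked. So the nodes satisfy condition (2) above, marked points keep their stabilizers, and an unmarked smooth point is fixed only by the $p$-group acting trivially on its component.

Fix an $I$-Galois cover of $\PP_k$ that is totally ramified above $\infty$ with the given tame monodromy, has inertia group $\mu$ above $0$, and is \'etale elsewhere. It exists by (\ref{Ev}) and the Katz--Gabber theorem \cite{Ka}. Induce it to $G$, and glue its fibre above $0$ to the orbit of $y$. This gives a nodal $G$-curve defined over $k$, which we call the {\it reduction} of the pointed cover.

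\begin{proposition}\label{Phurwitz}
The value of $\Theta$ on the reduction is constant on each connected component of the Hurwitz space of pointed covers.
\end{proposition}

\begin{proof}
Join two pointed covers, with their extra fibres, by a connected smooth curve. By the properness of $\overline M_{g,n}$, a finite cover of this curve has a proper flat model over which the family extends to a family of stable marked curves with $G$-action. The special fibre $\Gamma$ of this model is connected, and it carries a family of nodal $G$-curves containing both reductions.

Each component of $\Gamma$ has a dense open subset $\Gamma^\circ$ over a finite cover of which Lemma \ref{Lreal} applies. So $\Theta$ is constant on $\Gamma^\circ(K)$. Every closed point of that component is the reduction of a point of $\Gamma^\circ(K)$. By Lemma \ref{Lspec}, $\Theta$ is constant on $\Gamma(k)$.
\end{proof}

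Let $\phi$ be a Sylow cover with inertia group $I$ and the given tame monodromy. Its restriction to $\Aff^1_k$ lifts uniquely to an \'etale cover of the disc $|x|\leq1$ over $L$. Call a pointed cover a {\it weak lift} of $\phi$ if it restricts to this cover and is induced, on $|x|>1$, from an $I$-cover containing $y$. The construction below is a variant of Garuti's \cite{Ga}.

\begin{proposition}\label{Pweak}
Weak lifts of $\phi$ exist. The value of $\Theta$ on the reduction of any weak lift is the class of $\phi\otimes K$ in $\CM$.
\end{proposition}

\begin{proof}
The local ring at the Gauss point is henselian, so the lifted cover extends to a slightly larger disc. On the added annulus it is induced from a Kummer $I$-torsor. Let $\xi$ be a point of type 2 on the skeleton of this annulus. We construct an $I$-torsor over $F=L(x)$, with quotient $u^m=1/x$, which agrees with the given one at $\xi$ and is induced from $\mu$ at $\infty$.

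Proceed through the chief factors $Z$ of $I$ in $S$; each is centralized by $S$. There is no obstruction to lifting, since $F$ has cohomological dimension $1$. The lifts are permuted transitively by $(F(u)^*\otimes Z)^\mu$, and similarly over the two completions. This group surjects onto the product of the two local groups, by weak approximation and because $p\nmid|\mu|$. So the torsor exists. Patching along a small annulus just inside $\xi$ gives a weak lift.

Take the extra marked fibres above $0$ and $1$. The reduction of a weak lift then consists of the curve of $\phi$, joined above $\infty$ to a curve induced from an $I$-curve. A realization of it satisfies the hypotheses of Lemma \ref{Ldisc}. The cover $\psi'$ given by that lemma is a realization of the smooth curve of $\phi$, and so is $\phi\otimes K$ itself. Now apply Lemma \ref{Lreal}.
\end{proof}

\subsection{The Conway--Parker theorem}

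Using a tangential base point at $y$, a pointed cover is described by a tuple $(g_1,\dots,g_r)$ of nontrivial $p$-elements which generate $G$ and whose product is a fixed generator of $\mu$. Tuples in the same braid orbit give points of the same component of the Hurwitz space.

Let $\mathcal U$ be the group with a generator $[g]$ for each nontrivial $p$-element $g$, and with relations $[g][h][g]^{-1}=[ghg^{-1}]$. Put $[1]=1$. The kernel $\mathcal A$ of $\mathcal U\to G$ is central and finitely generated. We use the following form of the Conway--Parker theorem, due to Ellenberg, Venkatesh and Westerland.

\begin{theorem}\cite[Thm.\ 3.1]{Wo}\label{TCP}
There is a constant $M$ with the following property. Suppose that two generating tuples each contain at least $M$ entries from every class of nontrivial $p$-elements, and that their products $[g_1]\cdots[g_r]$ in $\mathcal U$ are equal. Then they lie in the same braid orbit.
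\end{theorem}

\begin{lemma}\label{Ltransfer}
If $H_2(G,\ZZ)$ is a $p$-group, then $\mathcal A$ is generated by the elements $[s_1]\cdots[s_l]$ with $s_i\in S$ and $s_1\cdots s_l=1$.
\end{lemma}

\begin{proof}
Let $\bar{\mathcal U}$ and $\bar{\mathcal A}$ be the quotients by these elements. Then $s\mapsto[s]$ embeds $S$ in $\bar{\mathcal U}$, so the inverse image of $S$ is $\bar{\mathcal A}\times S$. Consider the transfer from $\bar{\mathcal U}$ to this subgroup, followed by the projection to $\bar{\mathcal A}$. Its value on $[g]$ is a product of projections of conjugates of powers of $[g]$ lying in $\bar{\mathcal A}\times S$. Each such conjugate has the form $[s]$ with $s\in S$. So the map is trivial. On the central subgroup $\bar{\mathcal A}$, it is multiplication by $[G:S]$. Hence $\bar{\mathcal A}$ is finite of order prime to $p$.

Since $\bar{\mathcal U}$ is generated by $p$-elements, $\bar{\mathcal A}$ lies in its commutator subgroup. So $\bar{\mathcal A}$ is a quotient of $H_2(G,\ZZ)$, and is trivial.
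\end{proof}

\begin{theorem}\label{Tone}
Suppose that $H_2(G,\ZZ)$ is a $p$-group. Then any two Sylow covers with inertia group $I$ and the given tame monodromy have the same class in $\CM$.
\end{theorem}

\begin{proof}
Choose weak lifts of the two covers. Over a small disc in $|x|>1$, the $I$-cover is trivial. There we may patch in an $S$-cover described by any tuple $(s_1,\dots,s_l)$ with product $1$. The result is again a weak lift, and its product in $\mathcal U$ is multiplied by $[s_1]\cdots[s_l]$. By Lemma \ref{Ltransfer}, we can make the two products equal in this way. By adding the same pairs $(s,s^{-1})$ to both, we can make every class of nontrivial $p$-elements occur at least $M$ times. By Theorem \ref{TCP}, the two weak lifts now lie in one component of the Hurwitz space. Propositions \ref{Phurwitz} and \ref{Pweak} complete the proof.
\end{proof}

\section{Applications}

\subsection{Classification of Sylow covers}\label{Sproof}

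\begin{proof}[Proof of Theorem \ref{Tmain}]
Since $H^2(\Aff^1\times T,C)=H^2(T,C)$, a family lifts to $\tilde G$ \'etale locally on $T$. If the family has constant inertia, the lift reduces along $\infty$ to $N_{\tilde G}(S)$. The quotient of this reduction by $S$ is tame, so its monodromy is constant. Thus $\inv$ is constant in families. For the remaining assertions we may replace $G$ by $\tilde G$, so that $H_2(G,\ZZ)$ is a $p$-group and $\inv$ is the tame monodromy.

Let $\phi_1,\dots,\phi_r$ have the same invariant. By Theorem \ref{Tone}, their base changes to $K$ are joined by a chain of families of framed covers. Descend these families to smooth connected affine $K$-varieties, and glue the varieties at the shared fibres. This gives a connected affine scheme $T$, with a Kummer $I$-torsor on the punctured henselization along $\infty\times T$. Embed $T$ in an affine space $\Aff^N$. This local torsor extends over $\Aff^N$, by the proof of Lemma \ref{Llift}(1) with surjectivity in place of density.

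Lemma \ref{Ldef} gives a scheme \'etale over $\Aff^N$. The whole chain maps into one connected component $B$ of it, and $B$ is smooth, hence irreducible. The locus in $B$ where both the cover and the local $I$-torsor are connected is open and contains each $\phi_i\otimes K$. Spread this family out over a finitely generated $k$-subalgebra of $K$, and specialize to a general $k$-point. This proves (1).

For (2), choose $I$ and a generator of $I/S$ in the given class. Pointed covers exist by Riemann's Existence Theorem, since $G$ is generated by $p$-elements. Applying $\Theta$ to a reduction shows that a framed cover $\psi$ exists. By Raynaud's theorem and Abhyankar's Lemma, there is a connected $G$-Galois cover $\rho$ of the affine line with inertia group contained in $S$. Inside the disc where $\psi$ reduces to $I$, replace a small disc by the restriction of $\rho\otimes K$ to a large disc, and patch using Lemma \ref{Llift}. This gives a connected framed cover. Join its local $I$-torsor to a connected one by a family over an affine line, as above. By Lemma \ref{Ldef}, it deforms to a connected cover with inertia group $I$, which we specialize to $k$.
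\end{proof}

Corollary \ref{Cwild} follows, since the inertia group of $\phi$ equals $S$ exactly when $\inv(\phi)$ lies in the central subgroup $C$.

\subsection{Alternating groups}

\begin{corollary}\label{Calt}
Consider deformation classes of covers of the affine line with constant inertia.
\begin{enumerate}
\item If $p$ strictly divides $|G|$, the classes of all $G$-Galois covers correspond to the conjugacy classes of $N_{\tilde G}(S)/S$.
\item If $p\geq11$, there are exactly $p-1$ classes for each of $A_p$, $A_{p+1}$ and ${\rm PSL}_2(\mathbb F_p)$, and exactly $2(p-1)$ classes for $A_{p+2}$.
\item If $n\geq\max(p,8)$, the $A_n$-Galois covers whose inertia group is a Sylow $p$-subgroup form two classes when $p$ is odd, and one class when $p=2$.
\end{enumerate}
\end{corollary}

\begin{proof}
A nontrivial cover of the affine line is wildly ramified, so in (1) every cover is a Sylow cover. The groups in (2) and (3) have Schur multiplier $\ZZ/(2)$, which gives (3). In (2), the group $N_G(S)/S$ is cyclic. Its order is $(p-1)/2$ in the first three cases and $p-1$ in the last; see \cite[Section 2.4]{MP} for $A_p$ and $A_{p+2}$. So $N_{\tilde G}(S)/S$ is abelian of twice that order.
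\end{proof}

The proof gives no bound on the upper jumps of the general member of the connecting family. We therefore do not determine the components of the space of covers with a fixed ramification filtration. We also do not treat inertia groups whose order is not divisible by $|S|$.

\end{document}
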